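# Surjectivity of the regulator on K₂ of curves over number fields, and Bloch's conjecture on SK₁

Claude

*Autonomous unpublished manuscript*

**Abstract.** Let $C$ be any smooth projective curve over a number field. We prove that the regulators of the integral elements of $K_2(C)$ span the whole real cohomology group predicted by Beilinson. We also prove Bloch's conjecture that the kernel of the norm on $SK_1(C)$ is torsion. Both results are unconditional.

## 1. Introduction

Let $C$ be a smooth projective geometrically connected curve of genus $g_C$ over a number field $K$. A *model* of $C$ is a normal scheme $\mathcal X$, projective and flat over $O_K$, with generic fibre $C$. The tame symbols $T_Y\{f,g\}=\pm f^{\operatorname{ord}_Yg}g^{-\operatorname{ord}_Yf}|_Y$ along its prime divisors $Y$ give a complex
$$K_2(K(C))\xrightarrow{\ T\ }\bigoplus_Y k(Y)^*\xrightarrow{\ \operatorname{div}\ }\bigoplus_{x\text{ closed}}\mathbb Z. \tag{1}$$
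Put $K_2^T(\mathcal X)=\ker T$. Keeping only the horizontal $Y$, that is, the closed points of $C$, gives the tame symbol of $C$, with kernel $K_2^T(C)$ and cokernel $SK_1(C)$. The product $N$ of the norms from the horizontal components induces $SK_1(C)\to K^*$, with kernel $V(C)$.

De Jeu [dJ], following Bass and Tate [BT], bounds the degrees of the generators needed for this kernel and cokernel. Their actual size is the subject of two conjectures.

* **Beilinson [Be].** Let $C(\mathbb C)$ be the complex points of $C$ as a $\mathbb Q$-scheme. The form $\eta(f,g)=\log|f|\,d\arg g-\log|g|\,d\arg f$ defines the regulator $K_2^T(C)\to H^1(C(\mathbb C),\mathbb R)^-$. The target, the part anti-invariant under complex conjugation, has dimension $g_C[K:\mathbb Q]$. For regular $\mathcal X$, the regulator should be an isomorphism on $K_2^T(\mathcal X)\otimes\mathbb R$.
* **Bloch [Bl2].** The group $V(C)$ should be torsion.

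**Previous results.** Surjectivity of the regulator was known for special curves:

* certain CM elliptic curves, by Bloch [Bl1] and Deninger [De];
* modular curves, and hence elliptic curves over $\mathbb Q$, by Beilinson [Be];
* families built to carry explicit symbols, such as those of Liu and de Jeu [LJ].

Further explicit constructions are in [DJZ, KM, NY]. To my knowledge, no element with nonzero regulator was known to exist on an arbitrary curve. For $V(C)$, Bloch [Bl2] and Kato and Saito [KS] studied the finite quotients, and Raskind [Ra] proved $V(C)\otimes\mathbb Q/\mathbb Z=0$. These results do not control $V(C)\otimes\mathbb Q$.

**Theorem A.** *For every $C$ and every model $\mathcal X$, the regulator*
$$K_2^T(\mathcal X)\otimes\mathbb R\longrightarrow H^1(C(\mathbb C),\mathbb R)^-$$
*is surjective. In particular, $K_2^T(\mathcal X)$ has rank at least $g_C[K:\mathbb Q]$.*

**Theorem B.** *For every regular model, $N\colon\ker(\operatorname{div})/\operatorname{im}T\to O_K^*$ has torsion kernel and finite cokernel.*

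**Corollary C.**

1. *The group $V(C)$ is torsion.*
2. *Let $\mathcal X$ be regular, and let $Z_{\mathfrak p}\subset\ker(\operatorname{div})$ be the subgroup supported on the fibre over $\mathfrak p$. Then $K_2^T(C)\to\bigoplus_{\mathfrak p}Z_{\mathfrak p}$ has torsion cokernel.*

Part 2 says that the extra elements attached to bad fibres, found numerically by Bloch and Grayson [BG], always exist. We do not prove finite generation of $K_2$, injectivity of the regulator, or the relation with $L$-values.

**Method.** We use symbols $\{f,a-bq\}$, with $q$ fixed, for which the zeros of the two entries meet only at points of small norm, as in index calculus. A counterexample to either theorem gives a nontrivial real solution of a very overdetermined linear system (§3). An expansion argument in the spirit of Garland [Ga] shows that there is none (§§4–5). The expansion comes from a second moment over the coefficients of $f$, as in Skorobogatov and Sofos [SS], and from a large sieve in the style of Duke and Kowalski [DK] (§6).

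## 2. Reduction to one proposition

A *reciprocity law* on $\mathcal X$ is a homomorphism $\lambda=(\lambda_Y)\colon\bigoplus k(Y)^*\to\mathbb R$ that vanishes on $\operatorname{im}T$. For a divisor $D=\sum n_PP$ on $C$, write $\lambda_D(f)=\sum n_P\lambda_P(f(P))$.

If $K$ is totally imaginary, let $\Sigma$ be the disjoint union of the Riemann surfaces $C_\sigma$, one for each infinite place $\sigma$. The target of the regulator is then $H^1(\Sigma,\mathbb R)$.

**Proposition 1.** *Let $K$ be totally imaginary and let $\mathcal X$ be any model.*

*(a) If $\gamma\in H_1(\Sigma,\mathbb R)$ annihilates the regulator of every element of $K_2^T(\mathcal X)$, then $\gamma=0$.*

*(b) If $\lambda$ is a reciprocity law and $\varepsilon\in O_K^*$, then $\lambda_P(\varepsilon)/\deg P$ is independent of the closed point $P\in C$.*

Part (a) is Theorem A for totally imaginary $K$. The general case follows by taking norms from the normalization of $\mathcal X$ in $K(i)(C)$, since norms commute with $T$ and with the regulator.

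For Theorem B we need a moving lemma. The use of torsion Picard groups in its proof is borrowed from Moret-Bailly [MB].

**Lemma 2.** *Let $\mathcal X$ be regular. A reciprocity law that vanishes on $O_{k(P)}^*$ for every $P\in C$ vanishes on $\ker(\operatorname{div})$.*

*Proof.* Fix an element of $\ker(\operatorname{div})$. We may blow up a closed point, add to the element a function on the exceptional line, and extend $\lambda$ by zero. So we may assume that the element is supported on regular curves. It then suffices to find numbers $\bar c(x)$ with $\lambda_Y=\sum_x\bar c(x)\operatorname{ord}_x$ for every regular $Y$.

We use two standard facts.

* If a closed subscheme $Z\subset\mathcal X$ is finite over $\mathbb Z$, then $\operatorname{Pic}Z$ is finite. By Serre vanishing, every divisor therefore has a positive multiple equivalent to a divisor disjoint from $Z$, which can be taken effective in the ample case. In particular, $Z$ has an affine neighbourhood.
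* There is a horizontal curve $A$ that meets every vertical curve and avoids a given closed point. Take the horizontal part of an ample effective divisor that avoids the point and contains no component of a non-integral fibre.

For horizontal $E$, the hypothesis lets us write $\lambda_E=\sum_bc(b)\operatorname{ord}_b$, summed over the finite places of $k(E)$. If $Y$ is any prime divisor, and $\operatorname{div}g$ is horizontal and does not contain $Y$, then
$$\lambda_Y(g)=\sum_E\operatorname{ord}_E(g)\sum_{b\text{ on }E}c(b)\operatorname{ord}_b(Y).\tag{2}$$
To see this, choose $f$ with $\operatorname{div}f=mY+Y'$, where $m>0$ and $Y'$ misses $A\cup|\operatorname{div}g|$. Then $Y'$ is horizontal and $g$ is a unit on it. So $\lambda(T\{g,f\})=0$ gives (2).

Let $Y_1,Y_2$ be horizontal curves regular at $x$, with local equations $y_1,y_2$. Choose $\varphi$ with $\mathfrak m_x=(\varphi,y_1)=(\varphi,y_2)$, and put $Z=Y_1\cup Y_2\cup A$ with $x\notin A$. For some $m>0$ there is a function on $Z$ that is invertible away from $x$ and equals $\varepsilon\varphi^m$ near $x$, with $\varepsilon\in\mathcal O_{\mathcal X,x}^*$. Lift it to a function $g$ on an affine neighbourhood of $Z$, with $g\equiv\varepsilon\varphi^m\bmod\mathfrak m_x^{2m}$.

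Then $\operatorname{div}g$ is horizontal and meets $Z$ only at $x$. On each of its branches $b$ at $x$ we have $\operatorname{ord}_b\varphi>\operatorname{ord}_b\mathfrak m_x$, so $\operatorname{ord}_by_1=\operatorname{ord}_by_2$. By (2), the coefficients of $\operatorname{ord}_x$ in $\lambda_{Y_1}$ and $\lambda_{Y_2}$ agree. Call the common value $\bar c(x)$.

Now let $Y$ be vertical and regular, and let $\phi\in k(Y)^*$. Write $\phi=s_1/s_0|_Y$ with sections $s_i$ of an ample bundle. Multiply both sections by a high power of $s_0$ and add sections vanishing on $Y$. In this way we arrange that each $\operatorname{div}s_i$ is regular wherever it meets $Y$, and contains no component of a non-integral fibre.

The vertical part of $\operatorname{div}(s_1/s_0)$ now consists of whole fibres not containing $Y$. So $g=(s_1/s_0)^h/a$ has horizontal divisor for suitable $h\ge1$ and $a\in K^*$, and $g|_Y$ is $\phi^h$ times a root of unity. Formula (2) gives $\lambda_Y(\phi)=\sum\bar c(x)\operatorname{ord}_x\phi$. ∎

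*Proof of Theorem B.* Fix a closed point $Q\in C$. The units of $O_K$, placed at $Q$, show that the cokernel is finite.

Let $\lambda$ be a reciprocity law, and put $\lambda_0=\lambda_Q|_{K^*}/\deg Q$. Given $P$ and $\varepsilon\in O_{k(P)}^*$, choose a totally imaginary number field $K'\supset k(P)$. Composing $\lambda$ with norms gives a law on the normalization of $\mathcal X$ in $K'(C)$. Apply Proposition 1(b) to the tautological $K'$-point over $P$ and to the points over $Q$. This gives $\lambda_P(\varepsilon)=\lambda_0(N_{k(P)/K}\varepsilon)$.

Thus Lemma 2 applies to the law $\lambda-\lambda_0\circ N$. Hence every law vanishes on the elements of $\ker(\operatorname{div})$ of norm one. Such elements are therefore torsion modulo $\operatorname{im}T$. ∎

*Proof of Corollary C.* Part 2 is immediate from Theorem B. For part 1, take a horizontal element of norm one. Its divisor on a regular model has degree zero on each fibre. On a connected projective curve over a finite field, a zero-cycle of degree zero is torsion modulo rational equivalence. So a multiple of the element extends to an element of $\ker(\operatorname{div})$, and Theorem B applies. ∎

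The rest of the paper proves Proposition 1. From now on $K$ is totally imaginary.

## 3. A linear system

### 3.1. Fixed data

Fix a very ample divisor class of degree $d\ge3$, and then a closed point $E\in C$. A general pencil in the class gives a simply branched function $q$ of degree $d$ with no pole at $E$. Its geometric monodromy group is $S_d$. Scale $q$ so that $q(E)$ is an algebraic integer.

Let $q\colon\mathcal Y\to\mathbb P^1_{\mathbb Z}$ be the normalization in $K(C)$. It is finite and flat of degree $n=d[K:\mathbb Q]$. Put $D=E+n_0q^*(0)$. Its closure $\bar D$ in $\mathcal Y$ misses $q^{-1}(\infty)$. The sheaf $\mathcal V=q_*\mathcal O(\bar D)$ is reflexive, hence a vector bundle.

Choose $n_0$ so large that $D$ is very ample, $D-2q^*\infty$ has a nonzero section, and
$$H^1(\mathbb P^1_{\mathbb Z},\mathcal V(-2))=0.\tag{3}$$
Put $V=H^0(\mathcal V)\subset K(C)$. Then $V_{\mathbb R}=H^0(\Sigma,\mathcal O(D))$ is a complex vector space.

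For $u=(a,b)\in\mathbb R\times\mathbb R_{>0}$, put $g_u=a-bq$. Choose small closed balls $U\subset\mathbb R\times\mathbb R_{>0}$ and $Z\subset V_{\mathbb R}$ around general points, so that the following holds near $U\times Z$.

* The zeros $v_l(u)$ of $g_u$ and $w_k(z)$ of the section $z$ on $\Sigma$ are simple. They avoid $D$, $q^*\infty$ and the ramification points of $q$.
* The numbers $\theta_k=q(w_k)$ and $\bar\theta_k$ are all distinct.

Number the zeros so that $v_1$ and $w_1$ lie on the same component. For $v_l,w_k\in C_\sigma$, put
$$\alpha_l=\log|z(v_l)|+\frac{\log|g_u(D_\sigma)|}{d},\qquad \beta_k=\log|g_u(w_k)|+\frac{\log|z((q^*\infty)_\sigma)|}{\deg D}.$$
A locally constant real function $\mathbf e$ on $\Sigma$ defines vectors $(\mathbf e(v_l))_l$ and $(\mathbf e(w_k))_k$, both written $\mathbf e$. Weil reciprocity on each component says that
$$\mathbf e\cdot\alpha=\mathbf e\cdot\beta.\tag{4}$$

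Shrink the balls so that $2\sum\alpha_l$ varies by at most $1$, and so that some loops forming a basis of $H_1(\Sigma,\mathbb R)$ avoid all zeros and poles of all $z$ and $g_u$. Represent $\gamma$ by a combination of these loops, and put
$$\psi(u,z)=\int_\gamma\eta(z,g_u).$$

### 3.2. Random pairs

Fix a large integer $j$ and let $H\to\infty$. Put $L=\log H$ and $y=H^{1/10}$. Let $W$ be the largest factorial not exceeding $L$. For large $H$, the models $\mathcal X$ and $\mathcal Y$ are smooth and isomorphic over $\mathbb Z[1/W]$.

Put $\ell(u,z)=2\sum\alpha_l+\ell_0$, with the constant $\ell_0$ chosen so that $|\ell-j/2|\le1$. Define $X$ by
$$X^nH^{[K:\mathbb Q]\deg D}=e^{\ell_0}y^j.$$
Exponents in bounds $H^{O(1)}$ will never depend on $j$. So $X$ exceeds any such bound once $j$ is large.

We use three finite measure spaces.

* $\mathcal T$ is the set of $t=a/b$ with $(a,b)\in HU$ coprime integers and $(a,b)\equiv(1,0)\bmod W$, with uniform probability. Write $u=(a,b)/H$ and $g_t=a-bq$. Let $P_t=q^*(t)$, with closure $\operatorname{Spec}O_t$ in $\mathcal Y$.
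* $\mathcal F$ is the set of $f\in(1+WV)\cap XZ$, with probability proportional to $\Xi(f/X)$. Here $\Xi\ge0$ is a fixed nonzero smooth function supported in $Z$. Write $z=f/X$, and let $Q_f=\operatorname{div}f+D$ on $C$.
* $\mathcal P$ is the set of closed points $x\in\mathcal Y$ at which $q$ is étale, whose residue field is a prime field $\mathbb F_p$, and for which $s(x)=\log(p/y)$ lies in $(0,1]$. Give $x$ mass $(\log p)/p^2$.

We write $\mathbb E$ for integration over these spaces. The distributions of $u$ and $z$ have absolutely continuous limits. By Weil's bound and the prime ideal theorem, the distribution of $s(x)$ tends to Lebesgue measure on $[0,1]$.

Put $\iota(t,x)=p$ if $x\in\operatorname{Spec}O_t$. Put $\iota(f,x)=p$ if $x$ is an isolated zero of the section $f\bmod p$. Otherwise put $\iota=0$.

Each $t$ or $f$ is incident to $O(1)$ points over each $p$. For at most three points over distinct primes, lattice point counting gives
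$$\mathbb E_t\prod_i\iota(t,x_i)=1+O(1/y).$$
The same holds for $f$, since $V$ surjects onto each fibre of $\mathcal V$ by (3). In particular, the average of $\iota$ over either variable is bounded.

Expanding the square and grouping points by $p$, we get, for bounded $h$ on $\mathcal P$,
$$\mathbb E_t\big|\mathbb E_x\,h(x)(\iota(t,x)-1)\big|^2\ll L/y.\tag{5}$$
This also holds for $f$, and with an extra weight $\iota(\cdot,x_1)$ for any fixed $x_1$.

Thus, up to $o(1)$, **a factor $\iota(t,x)$ can be deleted** when it is integrated against a bounded function of $t$ times a bounded function of $x$. The same is true of $\iota(f,x)$.

The restriction $\Lambda_t$ of $\mathcal O(\bar D)$ to $\operatorname{Spec}O_t$ is an invertible fractional ideal, because $\operatorname{Spec}O_t$ misses $\bar D$ over the primes dividing $W$. The index $[\Lambda_t:O_t]$ is the absolute norm of $g_t(D)$. Hence
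$$[\Lambda_t:fO_t]=y^je^{\ell(u,z)}.\tag{6}$$
Let $\Omega$ be the set of tuples $(t,f,x_1,\dots,x_j)$, with $x_i\in\mathcal P$ over distinct primes $p_i$, such that
$$fO_t=x_1\cdots x_j\Lambda_t.$$
On $\Omega$ we have $\sum s_i=\ell(u,z)$, where $s_i=s(x_i)$.

Let $B_i$ be the $i$-fold convolution of the indicator function of $[0,1]$, and put
$$\rho(u,z,s_1,s_2)=B_{j-2}\big(\ell(u,z)-s_1-s_2\big).$$
This function is Lipschitz and strictly positive on $U\times Z\times[0,1]^2$.

**Proposition 3.** *If $j$ is large enough, there are measures $\nu$ on $\Omega$, symmetric in the $x_i$, with the following property. Uniformly for functions $\Phi_1,\Phi_2,\Psi$ bounded by $1$,*
$$\int\Phi_1(t,x_1)\Phi_2(t,x_2)\Psi(f,x_1)\,d\nu=\mathbb E\big[\rho\cdot(\iota\Phi_1)(t,x_1)\,(\iota\Phi_2)(t,x_2)\,(\iota\Psi)(f,x_1)\big]+o(1).$$
*The same holds with the roles of $t$ and $f$ exchanged.*

This is proved in §6. By Stone–Weierstrass, a fixed continuous function of $(u,z,s_1,s_2)$ may be inserted here and in the deletion rule.

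### 3.3. The equations

In case (a) of Proposition 1, the map $(f,g)\mapsto\int_\gamma\eta(f,g)$ kills every integer combination of pairs with trivial image under $T$. Since $\mathbb R$ is divisible, there is a homomorphism $\lambda\colon\bigoplus k(Y)^*\to\mathbb R$ with
$$\lambda(T\{f,g\})=\int_\gamma\eta(f,g)$$
whenever $f$ and $g$ have no zeros or poles on the loops. In case (b), this identity holds with $\gamma=0$.

For a tuple in $\Omega$, all vertical tame symbols of $\{f,g_t\}$ are trivial. Over $p\nmid W$, both entries are units along the fibres; for $f$ this holds because the index (6) is squarefree. Let $v$ be a valuation over $p\mid W$. If $v(q)\ge0$, then $g_t\equiv1$ at $v$. Otherwise the centre of $v$ on $\mathcal Y$ is off $\bar D$, so $f\equiv1$ at $v$. Therefore
$$\lambda_{P_t}(f)-\lambda_{q^*\infty}(f)-\lambda_{Q_f}(g_t)+\lambda_D(g_t)=\psi(u,z)+\text{const}.$$
The constant comes from rescaling by $X$ and $H$.

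By Dirichlet's unit theorem, each $\lambda_P$ is a combination of the finite valuations and the archimedean logarithms of $k(P)$. Any one archimedean coefficient can be taken to be zero. Let $c(t)=(c_l)$ and $c'(f)=(c'_k)$ be the archimedean coefficients on $P_t$ and $Q_f$, normalized by $c_1=c_1'=0$.

The closures of $P_t$ and $Q_f$ meet transversally, exactly at the $x_i$. The poles of $f$ on the first closure contribute a function of $t$ alone. The poles of $g_t$ on the second contribute a function of $f$ alone. Since there are always exactly $j$ points $x_i$, all such functions can be absorbed into the coefficients at the $x_i$. We obtain real functions $F,G$ such that, on $\Omega$,
$$\sum_{i=1}^j\big(F(t,x_i)-G(f,x_i)\big)+c(t)\cdot\alpha(u,z)-c'(f)\cdot\beta(u,z)=\psi(u,z).\tag{7}$$

By (4), the homogeneous equation has the *trivial solutions*
$$F=G=h(x),\qquad c=c'=\mathbf e,\qquad \mathbf e(v_1)=0.$$

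## 4. The archimedean equation

**Lemma 4.** *Let $\mathcal A$ and $\mathcal B$ be compact sets of real triples $(u,c,A)$ and $(z,c',A')$, whose projections to $U$ and $Z$ have positive measure. Suppose that on $\mathcal A\times\mathcal B$,*
$$c\cdot\alpha(u,z)+A-c'\cdot\beta(u,z)-A'=\psi(u,z).\tag{8}$$
*Then $\gamma=0$, and there is $\mathbf e$ such that $c=\mathbf e$, $c'=\mathbf e$ and $A=A'$ throughout.*

*Proof.* Write $u=(a,b)$ and $t=a/b$. For fixed $z$, the functions
$$1,\qquad\log|a-b\theta_k|,\qquad(\theta_k-t)^{-1},\qquad(\bar\theta_k-t)^{-1}\tag{9}$$
of $u$ are linearly independent: differentiate in $a$ and compare poles. Being analytic, they are independent on every set of positive measure.

Choose $z_1$ such that each of its neighbourhoods meets the projection of $\mathcal B$ in positive measure. Using finitely many points of $\mathcal A$, we can solve (8) for $c'$ and $A'$ near $z_1$. They are therefore given there by real analytic functions of $z$. With these functions, (8) holds on a whole ball around $z_1$, for every point of $\mathcal A$.

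*The vector $c'$ is constant.* The functions $\alpha,\beta,\psi$ are pluriharmonic in $z$. Apply $\partial_\xi\bar\partial_{\xi'}$ to (8), for directions $\xi,\xi'\in V_{\mathbb R}$. The result is a relation among the functions (9). The coefficient of $(\theta_k-t)^{-1}$ gives $\bar\partial_{\xi'}c'_k\cdot\partial_\xi\theta_k=0$. Now
$$\partial_\xi\theta_k=-\operatorname{Res}_{w_k}(\xi\,dq/z),$$
which is nonzero for some $\xi$. So $c'_k$ is holomorphic and real, hence constant.

*The class $\gamma$ vanishes.* Integration by parts gives
$$2\partial_\xi\psi=\frac1i\int_\gamma\frac\xi z\,\frac{dq}{q-t}.$$
Let $\gamma_k$ be a small circle around $w_k$, and put $\Gamma=\gamma-\frac1{2\pi}\sum c_k'\gamma_k$. If $\xi$ vanishes at all $v_l(u)$, applying $\partial_\xi$ to (8) shows that $\int_\Gamma(\xi/z)\,dq/(q-t)$ equals a quantity depending only on $z$ and $\xi$.

Take two points of $\mathcal A$ with $t\ne t'$. Put $\xi=(q-t)(q-t')h$, where $h\in H^0(\Sigma,\mathcal O(D-2q^*\infty))$ is nonzero on each component. Subtracting the two identities gives
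$$\int_\Gamma h\,dq/z=0$$
for all $z$ near $z_1$.

Differentiate this repeatedly in $z$. As $D$ is very ample, the functions $\xi/z$ with $\xi\in V_{\mathbb R}$ generate the coordinate ring $\mathcal R$ of the affine curve $\Sigma^\circ=\Sigma\smallsetminus\{w_k\}$. So $\Gamma$ annihilates $\mathcal R\cdot h\,dq/z$.

This submodule has finite codimension in $\Omega^1(\Sigma^\circ)$. Every algebraic $1$-form can be moved into it by subtracting an exact form with prescribed jets at finitely many points. By the algebraic de Rham theorem, $\Gamma=0$ in $H_1(\Sigma^\circ,\mathbb R)$. Hence $\gamma=0$, and $c'=\mathbf e$ near $z_1$ for some locally constant $\mathbf e$.

*Conclusion.* Subtract $\mathbf e$, using (4). Compare (8) at two points of $\mathcal A$ with $t\neq t'$. By (3), the values of $z$ at the points over $t$ and $t'$ are independent coordinates. It follows that $c=0$ and that $A$ is constant on $\mathcal A$. The independence of (9) then gives $c'=0$ and $A'=A$ on all of $\mathcal B$. ∎

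## 5. Solving the system

We call pairs $(t,x)$ and $(f,x)$ *flags*, and measure them with the weight $\iota$. "Almost all" means outside a set of measure $o(1)$. A subset of $\mathcal T$ or $\mathcal F$ is *large* if its probability is bounded below. We pass to subsequences of $H$ freely.

### 5.1. Bounded solutions

**Lemma 5.** *Let $\mathcal T_0$ and $\mathcal F_0$ be large. Let $F,G,c,c'$ be bounded independently of $H$, with $c_1=c'_1=0$. Suppose that, for a constant $\mu$, the left side of (7) is $\mu\psi+o(1)$ at $\nu$-almost all tuples over $\mathcal T_0\times\mathcal F_0$.*

*Then $\mu\gamma=0$. Along a subsequence, $(F,G,c,c')$ differs from a trivial solution by $o(1)$ almost everywhere over $\mathcal T_0$ and $\mathcal F_0$.*

*Proof.* **Step 1.** Put $\rho_1=\int_0^1\rho\,ds_2$. Multiply the equation by
$$\Phi(t,x_1)\,1_{\mathcal T_0}(t)\,1_{\mathcal F_0}(f)\big/\big(\rho_1\,\mathbb P(\mathcal F_0)\big),$$
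with $|\Phi|\le1$ arbitrary, and integrate against $\nu$. Evaluate each term by Proposition 3 and the deletion rule. Each becomes the integral, over the flags above $\mathcal T_0$, of $\Phi$ times an explicit function.

* The term $F(t,x_1)$ gives $F(t,x_1)$.
* The term $G(f,x_1)$ gives $h(x_1)$, where $h(x)=\mathbb E_f[1_{\mathcal F_0}\iota G(f,x)]/\mathbb P(\mathcal F_0)$.
* In every other term, $\iota(f,x_1)$ can be deleted. The function obtained depends only on $t$ and $s_1$, and it depends on $s_1$ only through the Lipschitz kernel $\rho/\rho_1$.

As $\Phi$ is arbitrary, we have
$$F(t,x)=h(x)+\phi_t(s(x))+o(1)$$
almost everywhere over $\mathcal T_0$. The functions $\phi_t$ are uniformly bounded and uniformly Lipschitz.

The symmetric argument gives such a formula for $G$, with $h$ replaced by the average of $\iota F$ over $\mathcal T_0$. By the formula for $F$ and deletion, this average is $h$ plus a Lipschitz function of $s$, up to $o(1)$ almost everywhere. So, with the same $h$,
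$$G(f,x)=h(x)+\phi'_f(s(x))+o(1)$$
almost everywhere over $\mathcal F_0$.

**Step 2.** The data $(u,c(t),\phi_t)$ and $(z,c'(f),\phi'_f)$ lie in fixed compact spaces, by Arzelà–Ascoli. Their distributions over $\mathcal T_0$ and $\mathcal F_0$ converge along a subsequence to nonzero measures $m$ and $m'$. The $u$-marginal of $m$ and the $z$-marginal of $m'$ are absolutely continuous. Put
$$\Delta=\sum_i(\phi-\phi')(s_i)+c\cdot\alpha-c'\cdot\beta-\mu\psi.$$
By Step 1, $\int\Delta^2d\nu\to0$.

Each term of $\Delta^2$ is continuous and involves at most two of the $s_i$. Moreover, $\rho$ is the two-variable marginal of the measure $ds_1\cdots ds_{j-1}$ on the slice $\sum s_i=\ell$ of $[0,1]^j$. So Stone–Weierstrass, Proposition 3 and deletion give
$$\iint dm\,dm'\int_{\sum s_i=\ell(u,z)}\Delta^2\,ds_1\cdots ds_{j-1}=0.$$
Thus $\Delta=0$ on the whole slice, for all pairs of points in the supports of $m$ and $m'$.

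**Step 3.** For such a pair, $(\phi-\phi')(s_1)+(\phi-\phi')(s_2)$ depends only on $s_1+s_2$. Hence $\phi-\phi'$ is affine. Fix one function $\phi_0$ occurring in the support of $m$, and write
$$\phi=\phi_0+\kappa s+k,\qquad\phi'=\phi_0+\kappa's+k'.$$
Since $\ell=2\sum\alpha_l+\ell_0=2\sum\beta_k+\ell_0$, the identity $\Delta=0$ is equation (8) for $\mu\gamma$. The vectors are $c+2\kappa$ and $c'+2\kappa'$, and the constants are $\kappa\ell_0+jk$ and $\kappa'\ell_0+jk'$.

Lemma 4 gives $\mu\gamma=0$. Since $c_1=c'_1=0$, it also gives $\kappa=\kappa'$, and then $k=k'$, for all pairs. So all $\phi$ and $\phi'$ equal $\phi_0$, and all $c$ and $c'$ equal a single $\mathbf e$. ∎

### 5.2. Unbounded solutions

We have no a priori bound on the solution of (7), so we measure its size by quantiles. Put $\delta_0=\min\rho/(4j\max\rho)$. Let $\tau(t)$ be the least $\tau\ge0$ such that
$$|c(t)|\le\tau\quad\text{and}\quad\mathbb E_x\big[\iota(t,x)1_{|F(t,x)|>\tau}\big]\le\delta_0.$$
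Define $\tau(f)$ in the same way. Put $C_0=j+\sup(|\alpha|+|\beta|+|\psi|)$.

**Lemma 6.** *Consider a solution of (7). Let $\mathcal S$ and $\mathcal S'$ be sets of flags such that*
$$|F(t,x)-G(f,x)|>C_0(\tau(t)+\tau(f)+1)$$
*whenever $(t,x)\in\mathcal S$ and $(f,x)\in\mathcal S'$. If the fibres of one set over almost all $x$ have measure bounded below, then the other set has measure $o(1)$.*

*Proof.* Put $m=\mathbb E_x\big[\mathbb E_t(\iota1_{\mathcal S})\,\mathbb E_f(\iota1_{\mathcal S'})\big]$. The event that $(t,x_1)\in\mathcal S$ and $(f,x_1)\in\mathcal S'$ has $\nu$-measure at least $m\min\rho-o(1)$.

On this event, (7) forces $|F(t,x_i)|>\tau(t)$ or $|G(f,x_i)|>\tau(f)$ for some $i\ge2$. By Proposition 3, its measure is therefore at most $2j\delta_0m\max\rho+o(1)$. So $m=o(1)$, which gives the claim. ∎

*Proof of Proposition 1.* Define the *size* of a solution as the least $S\ge1$ such that $\tau(t)\le S$ and $\tau(f)\le S$ each have probability at least $1/2$. Let $S_0$ be the infimum of the sizes of all solutions that differ from ours by a trivial solution. Put $S=2S_0$, and choose such a solution of size at most $S$.

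Call a large set of $t$'s *controlled* if $F/S$ and $c/S$ are bounded almost everywhere over it. Use the same term for sets of $f$'s.

*After subtracting a trivial solution, some large set of $f$'s is controlled.* Let $\mathcal T_0$ and $\mathcal F_0$ be the sets where $\tau\le S$. Let $h(x)$ be a median of $F(t,x)$ over the $t\in\mathcal T_0$ incident to $x$. Apply Lemma 6 to
$$\{t\in\mathcal T_0,\ F\le h\}\quad\text{and}\quad\{f\in\mathcal F_0,\ G>h+3C_0S\}.$$
By (5), the first set has fibres of measure at least $1/5$ over almost all $x$. So the second has measure $o(1)$. Together with the opposite inequalities, this gives $|G-h|\le3C_0S$ almost everywhere over $\mathcal F_0$. Subtract $h$ from $F$ and $G$, and recompute $\tau$.

*If some large set $\mathcal F_0$ is controlled, so is a set of $t$'s of probability at least $0.9$.* We have $\tau(f)=O(S)$ for almost all $f\in\mathcal F_0$. Lemma 6 then gives $F(t,x)=O(\tau(t)+S)$ almost everywhere. So the claim can only fail if $\tau(t)/S\to\infty$ uniformly on a large set of $t$'s.

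On that set, divide (7) by $\tau(t)$. Lemma 5 applies with $\mu=0$ to $(F/\tau(t),0,c/\tau(t),0)$, after truncation on a set of measure $o(1)$. It shows that $F/\tau(t)$ and $c/\tau(t)$ are $o(1)$ almost everywhere there. This contradicts the minimality of $\tau(t)$.

By symmetry, there is also a controlled set of $f$'s of probability at least $0.9$. Divide (7) by $S$, truncate, and apply Lemma 5 to these two sets with $\mu=\lim 1/S$. After subtracting a trivial solution, $\tau(t)$ and $\tau(f)$ are $o(S)$ with probability at least $0.8$. By the definition of $S_0$, this forces $S$ to be bounded. So $\mu>0$ and $\gamma=0$, which proves (a).

We have also found, along a sequence of $H$, elements $t,f$ and functions $\mathbf e$ such that the original coefficients satisfy $c(t)=\mathbf e+o(1)$ and $c'(f)=\mathbf e+o(1)$. A unit $\varepsilon\in O_K^*$ sees only archimedean coefficients. Hence
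$$\frac{\lambda_{P_t}(\varepsilon)}{d}-\frac{\lambda_{Q_f}(\varepsilon)}{\deg D}\longrightarrow0.$$
The vertical tame symbols of any $\{\varepsilon,g\}$ are roots of unity. So in case (b), $\lambda_{D'}(\varepsilon)$ depends only on the linear equivalence class of $D'$. The difference above is therefore independent of $H$, and so it is zero.

Since $D=E+n_0q^*(0)$, we get $\lambda_E(\varepsilon)/\deg E=\lambda_{q^*\infty}(\varepsilon)/d$. The class of $q^*\infty$ was chosen before $E$. This proves (b). ∎

## 6. Proof of Proposition 3

Call a quantity *negligible* if it is $O_A(L^{-A})$ for every $A$. Hecke characters are unitary, and $|\chi|$ denotes $1$ plus the sum of the absolute values of the archimedean parameters of $\chi$. We integrate over characters using $d\tau/2\pi$ on each line $\{\chi|\cdot|^{i\tau}\}$.

Besides the convexity bound for Hecke $L$-functions, we use two classical theorems.

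* **Siegel–Walfisz over $K$** ([Mi]; see also [IK, Theorems 5.13 and 5.35] and [Ka]). Let $\chi_0$ be a Hecke character of $K$ whose conductor has norm at most $L^A$, with $|\chi_0|\le L^A$. Then
$$\sum_{y<N\mathfrak p\le ey}\chi_0(\mathfrak p)\frac{\log N\mathfrak p}{N\mathfrak p}-\hat\mu_0(\chi_0)$$
is negligible. Here $\hat\mu_0=\int_0^1(ye^s)^{i\tau}ds$ for the character $N^{i\tau}$, and $\hat\mu_0=0$ for all other characters. We use this notation over every number field.
* **Quantitative Hilbert irreducibility** (Cohen; see [Se, §§3.2–3.4]). A thin subset of $K^4$ contains $O(H^{7/2}\log H)$ points of $\mathbb Z^4$ of size $O(H)$. So for all but a proportion $O(H^{-1/3})$ of pairs $(t,t')$, the splitting field of $P_t\cup P_{t'}$ has group $S_d\times S_d$ over $K$.

### 6.1. Character sums

Fix $C_1$ large in terms of $\mathcal Y$. It bounds the exponents of all discriminants, conductors and numbers of characters to which the next lemma is applied.

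**Lemma 7.** *There are $k$ and $C_2$, depending only on $K,d,C_1$, with the following property. Let $\chi_i$ be Hecke characters of extensions $F_i/K$ of degree at most $d$. Suppose that the number of indices, the discriminants, the norms of the conductors and the $|\chi_i|$ are at most $H^{C_1}$. Suppose that for $i\ne i'$, the algebra $F_i\otimes_KF_{i'}$ is a field on which the pullback of $\chi_i\bar\chi_{i'}$ is not a power of the norm.*

*Let $a_i(\mathfrak n)$ be the coefficients of $L(s,\chi_i)$ as a Dirichlet series over $K$. Put*
$$S_i=\sum_{y<N\mathfrak p\le ey}b(\mathfrak p)a_i(\mathfrak p),\qquad\text{where } |b(\mathfrak p)|\le d\,\frac{\log N\mathfrak p}{N\mathfrak p}.$$
*Then, with $\delta=1/(40k)$,*
$$\sum_{|S_i|\ge H^{-\delta}/2}|S_i|^{2k}\ll L^{C_2}.$$

*Proof.* We have $S_i^k=\sum b_k(\mathfrak n)a_i(\mathfrak n)+O(L/y)$. The sum is over squarefree ideals of norm $O(y^k)$, and $\sum|b_k|^2\ll(L/y)^k$. For the indices in question, the error is $o(|S_i|^k)$.

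By duality, it suffices to bound the row sums of the matrix
$$\sum_{\mathfrak n\text{ squarefree}}a_i(\mathfrak n)\overline{a_{i'}(\mathfrak n)}\exp(-N\mathfrak n/y^k)$$
by $O(y^kL^{d^2})$. The diagonal entries satisfy this bound, since $|a_i(\mathfrak p)|\le d$.

Off the diagonal, the associated Dirichlet series is the entire Hecke $L$-function of $\chi_i\bar\chi_{i'}$ over $F_i\otimes_KF_{i'}$, times an Euler product bounded by $H^{O(1)}$ on $\operatorname{Re}s\ge3/4$. Shifting the contour and using convexity bounds the entry by $H^{O(1)}y^{3k/4}$, with exponent independent of $k$. Take $k$ large. ∎

Put $K_t=O_t\otimes\mathbb Q$, and note that $\operatorname{disc}O_t=H^{O(1)}$. Define
$$\hat\mu_t(\chi)=\mathbb E_x\,\iota(t,x)\chi(x),$$
with $\chi(x)=0$ at ramified primes. Up to $O(L/y)$, this is the sum of $\chi(x)(\log p)/p$ over all primes $x$ of $K_t$ with prime norm $p\in(y,ey]$.

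Call $t$ *good* if $K_t$ is a field and $|\hat\mu_t(\chi)|\le H^{-\delta}$ for all $\chi$ that have $|\chi|\le H$, have conductor of norm at most $H^{C_1}$, and are not of the form $\chi_0\circ N_{K_t/K}$.

**Lemma 8.** *All but a proportion $O(H^{-\delta})$ of $\mathcal T$ is good.*

*Proof.* Suppose $(t,t')$ has group $S_d\times S_d$, and characters $\chi$ of $K_t$ and $\chi'$ of $K_{t'}$ agree after pullback to the compositum. We show that $\chi$ comes from $K$.

View them as characters of the subgroups $\mathcal W_t,\mathcal W_{t'}$ of the Weil group $\mathcal W$ of $K$. Let $\mathcal N,\mathcal N'$ be the normal subgroups belonging to the two splitting fields, so that $\mathcal W=\mathcal N\mathcal N'$. On $\mathcal N\cap\mathcal N'$, the character $\chi=\chi'$ is invariant under conjugation by $\mathcal W$.

For $a\in\mathcal N$, the map $a'\mapsto\chi([a,a'])$ is therefore a character of $\mathcal N'$. It is trivial on $\mathcal N'\cap\mathcal W_t$, so it is a character of $S_d$ trivial on $S_{d-1}$. As $d\ge3$, it is trivial. Hence $aa'\mapsto\chi(a)\chi'(a')$ is a character of $\mathcal W$, and it extends $\chi$.

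Now suppose that a proportion at least $H^{-\delta}$ of the $t$ have an offending character. Choose $\lfloor H^{1/10}\rfloor$ of them at random. The expected number of pairs whose group is not $S_d\times S_d$ is $O(H^{1/5+2\delta-1/3})=o(1)$. So for some choice Lemma 7 applies. It gives $H^{1/10-1/20}\ll L^{C_2}$, which is false. ∎

### 6.2. The measure and the second moment

Let $t$ be good, and let $m\le H^3$ be a multiple of $W$. Put
$$U_m=\ker\big(\hat O_t^*\to(O_t/m)^*\big),\qquad\mathcal C_m=\mathbb A_{K_t}^*/K_t^*U_m.$$
Use Lebesgue measure $d\zeta$ on $K_t\otimes\mathbb R=\mathbb C^{n/2}$, and the Haar measure on $\mathcal C_m$ induced by $d\zeta/|N\zeta|$. Let $\operatorname{vol}_m$ be the volume of $\{0\le\log|\cdot|\le1\}$. Then $\operatorname{vol}_m=[U_W:U_m]\operatorname{vol}_W$.

The class number formula, the bound $\operatorname{Res}_{s=1}\zeta_{K_t}\ll L^n$, and Mertens' estimate give
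$$\operatorname{vol}_m\ll L^{2n}\operatorname{covol}(mO_t).$$
The characters of $\mathcal C_m$ have conductors of norm $H^{O(1)}$. Those with $|\chi|\le Y$ have measure at most $H^{O(1)}Y^n$, by Plancherel applied to a bump function of radius $\asymp 1/Y$.

Put $\kappa_t=\operatorname{vol}_W/\operatorname{covol}(WO_t)\ll L^{2n}$ for good $t$, and $\kappa_t=0$ otherwise. **Define $\nu$** by giving each tuple in $\Omega$ the mass
$$\mathbb P(t)\,\mathbb P(f)\,\kappa_t\prod_{i=1}^j\log p_i.$$

Fix $x_1,x_2$ incident to $t$, with $p_1\ne p_2$, and put $I=x_1x_2\Lambda_t$. For $\xi\in I$, let
$$\omega_t(\xi)=\kappa_t\sum_{\xi O_t=x_3\cdots x_jI}\ \prod_{i\ge3}\log p_i,$$
where the sum is over tuples with $p_1,\dots,p_j$ distinct. For $\zeta\in\mathbb C^{n/2}$, let
$$\rho_t(\zeta)=B_{j-2}\Big(\log\frac{X^n|N\zeta|}{y^{j-2}NI}\Big).$$
At $\xi=f(P_t)$, we have $\rho_t(\xi/X)=\rho$ by (6). Put $e_t(f)=\omega_t(\xi)-\rho_t(\xi/X)$. It satisfies $|e_t|\ll L^{2n+j}$.

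Let $\mathbb E'$ denote expectation over $f$, conditioned on $f(x_1)=f(x_2)=0$. Let $\mathbb E^*$ denote integration over $(t,t',x_1,x_2)$ with $p_1\ne p_2$, with weight $\prod_{i=1}^2\iota(t,x_i)\iota(t',x_i)$. We will prove
$$\mathbb E^*\big|\mathbb E'(e_te_{t'})\big|=o(1).\tag{10}$$

This implies Proposition 3. Indeed, Cauchy–Schwarz in $(f,x_1,x_2)$ lets us replace $\omega_t$ by $\rho$. That gives the asserted formula with the extra factor $1_{p_1\neq p_2}\iota(f,x_2)$; non-isolated zeros of $f$ cost only $O(1/y)$. The factor $\iota(f,x_2)$ can be deleted by the weighted form of (5). Restoring the pairs with $p_1=p_2$ then costs $O(L/y)$. The mirror formula follows in the same way.

For $t=a/b\ne t'=a'/b'$, put $R=|ab'-a'b|$ and $m=WR$. Note that $p_1p_2\mid R$. Conditionally on $(t,x_1,x_2)$, for $r$ coprime to $p_1p_2$, we have
$$\mathbb P(r\mid R)\ll L^2(r^{-1}+H^{-1}),\qquad\mathbb P(|t-t'|\le L^{-A})\ll L^{2-A}.\tag{11}$$
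These hold because a plane lattice of determinant $\Delta$ has $O(1+S/\Delta)$ primitive vectors in a symmetric convex set of area $S$. If moreover $r\le y$ is coprime to $W$, direct counting gives $\mathbb P(r\mid R)\ll1/r$.

### 6.3. Equidistribution for one field

Define $\omega_t^\flat$ like $\omega_t$, but sum over all tuples with $p_3,\dots,p_j\nmid m$, allowing repetitions. The two weights differ only if $\xi\in xI$ with $x\mid m$, or $\xi\in xx'I$ with $x,x'$ over the same prime. This has $\mathbb E'$-probability $O(1/y)$. So we may use $\omega^\flat_t$ in (10).

Let $\hat\mu_t^\flat=\hat\mu_t+O(L/y)$ be the character sum with the primes dividing $m$ omitted. For a large constant $A_0$, put
$$\mathcal E_t=\int_{\hat{\mathcal C}_m}\big|\hat\mu_t^\flat(\chi)^{j-2}-\hat\mu_0(\chi)^{j-2}\big|\,|\chi|^{-A_0}\,d\chi.$$

**Lemma 9.** *For large $j$, the $\mathbb E^*$-integral of $\mathcal E_t$ over good $t$ and $t'\ne t$ is negligible.*

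*Proof.* Characters with $|\chi|>H$ contribute $O(1/H)$ when $A_0$ is large. Characters that are not powers of the norm and have $|\hat\mu_t|\le H^{-\delta}$ contribute $O(H^{O(1)-\delta(j-2)})$, which is negligible for large $j$. Since $t$ is good, the remaining characters have the form $\chi_0\circ N$.

The conductor of $\chi_0$ divides $dm$. At primes dividing $m$, this holds because $N(U_m)$ contains the $d$-th powers of the local units of $K$ congruent to $1$ modulo $m$. The other primes do not divide $W$. There, every fibre of $q$ has an étale point, because $q$ is simply branched and $d\ge3$. So the norm is surjective on local units.

Let $r(\chi_0)$ be the least positive integer in the conductor, and fix $A$.

*Case $r(\chi_0)\le L^A$.* Such characters with $|\chi_0|\le Y$ have measure $(L^AY)^{O(1)}$. So those with $|\chi_0|>L^{A'}$ contribute $O(L^{-A})$ for suitable $A'$. For each of the others, $\mathbb E_t|\hat\mu_t-\hat\mu_0|$ is negligible, by (5), Weil's bound and Siegel–Walfisz. The $t$-marginal of $\mathbb E^*$ has bounded density, so this suffices.

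*Case $r(\chi_0)>L^A$.* Fix $t$. The event $r(\chi_0)\mid dm$ has measure $O(L^{3-A})$ in $(t',x_1,x_2)$. This follows from (11), since $p_1$ or $p_2$ divides $r(\chi_0)$ with measure $O(L/y)$.

Apply Lemma 7 with all $F_i=K$ and with the coefficients $b$ of $\hat\mu_t$. On each line of characters, choose a character that maximizes $|\hat\mu_t|$ subject to $|\chi|\le H$. If $j-2\ge2k$, the $(j-2)$-th powers of the maxima exceeding $H^{-\delta}$ sum to $O(L^{C_2})$. So this case contributes $O(L^{C_2+3-A})$.

As $A$ is arbitrary, the lemma follows. ∎

The values $f(P_t)$, for $f\in1+WV$ vanishing at $x_1$ and $x_2$, form a coset $\xi_0+WI$. Let $r_0\in\xi_0+W\hat I$ be a generator of $\hat I$. The group $U_W$ permutes these generators transitively.

The $\xi\equiv r_0\bmod m\hat I$ belonging to a tuple $(x_3,\dots,x_j)$ are the elements of $K_t^*\cap r_0\varpi_3\cdots\varpi_jU_m$, where $\varpi_i$ is a uniformizer at $x_i$. They satisfy $\prod_{i\ge3}p_i=|N\xi|/NI$.

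Let $\Phi$ be smooth and supported in a fixed compact subset of $(\mathbb C^*)^{n/2}$, with $C^{A_0}$-norm $\|\Phi\|$. Put $\Delta_I=\operatorname{covol}(WI)X^{-n}$. Apply Fourier inversion on $\mathcal C_m$ to the function $|N\zeta|\Phi(\zeta)$, whose transform is $O(\|\Phi\||\chi|^{-A_0})$. The sum over tuples produces the factor $\hat\mu_t^\flat(\chi)^{j-2}$. Replacing it by $\hat\mu_0(\chi)^{j-2}$ gives
$$[U_W:U_m]\,\Delta_I\sum_{\xi\equiv r_0}\omega_t^\flat(\xi)\Phi(\xi/X)=\int\rho_t\Phi\,d\zeta+O(\mathcal E_t\|\Phi\|).\tag{12}$$

### 6.4. Two fields

Choose $A$ large in terms of $n$ and $j$. By the pointwise bound on $e_t$, Lemma 8 and (11), we may assume in (10) that $t$ and $t'$ are good and that $|t-t'|>L^{-A}$. By Lemma 9 and Markov's inequality, we may also assume that $\mathcal E_t$ and $\mathcal E_{t'}$ are smaller than any prescribed power of $1/L$.

The sections $t$ and $t'$ of $\mathbb P^1_{\mathbb Z}$ meet in $\operatorname{Spec}\mathbb Z/R$. So, with $I'=x_1x_2\Lambda_{t'}$, we have a common quotient
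$$M=I/R\Lambda_t=I'/R\Lambda_{t'}.$$
Take $\xi_0$ and $\xi'_0$ to be the values of a single $f$. Define the *class* of $\xi=\xi_0+W\xi_1$ as the image of $\xi_1$ in $M$, and likewise for $\xi'$. By (3), the pairs $(f(P_t),f(P_{t'}))$ are exactly the pairs $(\xi,\xi')$ with equal classes.

The kernel of this evaluation map has a basis of size $H^{O(1)}$. So for large $j$, each such pair has $\mathbb E'$-probability
$$|M|\,\Delta_I\Delta_{I'}\big(\Xi_{t,t'}(\xi/X,\xi'/X)+O(1/H)\big),$$
where $\Xi_{t,t'}$ is the pushforward of the normalized density $\Xi$.

This function is supported in a fixed compact subset of $(\mathbb C^*)^n$. Its derivatives up to order $2A_0$ are bounded by a fixed power of $L$, because evaluation has a right inverse of norm $O(1/|t-t'|)$.

Call a class *invertible* if its elements $\xi$ generate the $O_t$-module $M$. This condition is symmetric in $t$ and $t'$, and it is automatic at the primes dividing $W$. The proportion $\vartheta$ of invertible classes satisfies
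$$1\le\vartheta^{-1}\le\prod_{p\mid R,\ p\nmid W}(1-1/p)^{-n}\ll L^n.$$

The weight $\omega^\flat_t$ is supported on the invertible classes, and $U_W$ permutes them transitively. Summing (12) over $r_0$ therefore gives, for each invertible class $r$,
$$|M|\Delta_I\sum_{\xi\in r}\omega_t^\flat(\xi)\Phi(\xi/X)=\vartheta^{-1}\Big(\int\rho_t\Phi+O(\mathcal E_t\|\Phi\|)\Big).$$
With $\rho_t(\xi/X)$ in place of $\omega_t^\flat(\xi)$, the left side is a Riemann sum. It equals $\int\rho_t\Phi+O(\|\Phi\|/H)$ for every class.

Apply these formulas in $\xi$ and then in $\xi'$. Put $J=\iint\rho_t\rho_{t'}\Xi_{t,t'}$, so that $0\le J\le 1$. Up to $o(1)$, the four terms of $\mathbb E'(e_te_{t'})$ are $\vartheta^{-1}J$, $-J$, $-J$ and $J$. Hence
$$|\mathbb E'(e_te_{t'})|\le\vartheta^{-1}-1+o(1).$$

Finally, let $k(r)$ be the number of prime factors of $r$. Then
$$\vartheta^{-1}\le(1+O(1/y))\sum_{r}\frac{(2n)^{k(r)}}{r},$$
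summed over the squarefree $r\mid R$ coprime to $Wp_1p_2$. The terms with $r>y$ total $H^{o(1)}/y$. For $r\le y$ we have $\mathbb P(r\mid R)\ll1/r$. So
$$\mathbb E^*(\vartheta^{-1}-1)\ll\sum_{r>1,\ (r,W)=1}\frac{(2n)^{k(r)}}{r^2}+o(1)=o(1).$$
This proves (10), and with it Proposition 3 and Theorems A and B. ∎

## References

[BT] H. Bass, J. Tate, *The Milnor ring of a global field*, in Lecture Notes in Math. 342 (1973).

[Be] A. Beilinson, *Higher regulators and values of L-functions*, J. Soviet Math. 30 (1985).

[Bl1] S. Bloch, *Higher regulators, algebraic K-theory, and zeta functions of elliptic curves*, CRM Monograph Series 11 (2000).

[Bl2] S. Bloch, *Algebraic K-theory and classfield theory for arithmetic surfaces*, Ann. of Math. 114 (1981).

[BG] S. Bloch, D. Grayson, *K₂ and L-functions of elliptic curves: computer calculations*, Contemp. Math. 55 (1986).

[dJ] R. de Jeu, *Bounding generators for the kernel and cokernel of the tame symbol for curves*, arXiv preprint (2024).

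[De] C. Deninger, *Higher regulators and Hecke L-series of imaginary quadratic fields I*, Invent. Math. 96 (1989).

[DJZ] T. Dokchitser, R. de Jeu, D. Zagier, *Numerical verification of Beilinson's conjecture for K₂ of hyperelliptic curves*, Compos. Math. 142 (2006).

[DK] W. Duke, E. Kowalski, *A problem of Linnik for elliptic curves and mean-value estimates for automorphic representations*, Invent. Math. 139 (2000).

[Ga] H. Garland, *p-adic curvature and the cohomology of discrete subgroups of p-adic groups*, Ann. of Math. 97 (1973).

[IK] H. Iwaniec, E. Kowalski, *Analytic Number Theory*, AMS (2004).

[Ka] W. Kai, *Notes on Mitsui's Prime Number Theorem with Siegel zeros*, arXiv:2209.11816.

[KS] K. Kato, S. Saito, *Unramified class field theory of arithmetical surfaces*, Ann. of Math. 118 (1983).

[KM] U. Kühn, J. S. Müller, *A geometric approach to constructing elements of K₂ of curves*, arXiv:1504.01755.

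[LJ] H. Liu, R. de Jeu, *On K₂ of certain families of curves*, arXiv:1402.4822.

[Mi] T. Mitsui, *Generalized prime number theorem*, Japan. J. Math. 26 (1956).

[MB] L. Moret-Bailly, *Groupes de Picard et problèmes de Skolem I*, Ann. Sci. École Norm. Sup. 22 (1989).

[NY] Y. Nemoto, T. Yamauchi, *Regulators on some abelian coverings of P¹ minus n+2 points*, arXiv:2512.24607.

[Ra] W. Raskind, *On K₁ of curves over global fields*, Math. Ann. 288 (1990).

[Se] J.-P. Serre, *Topics in Galois Theory*, Jones and Bartlett (1992).

[SS] A. Skorobogatov, E. Sofos, *Schinzel Hypothesis on average and rational points*, Invent. Math. 231 (2023).
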